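\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bV}{\mathbf V}
\newcommand{\err}{\mathrm{err}}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
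\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp spacetime bounds for energy-critical NLS]{Sharp spacetime bounds for the focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $iu_t+\Delta u=-|u|^{\frac4{d-2}}u$ for $d\geq5$, with no symmetry assumption. Killip and Visan showed that if $\sup_t\|\nabla u(t)\|_2^2\leq\|\nabla W\|_2^2-\delta$, where $W$ is the ground state, then the scattering size of $u$ is bounded by some function of $\delta$. We prove that the best such bound is asymptotic to $c_d\,\delta^{-2/(d-2)}$ as $\delta\to0$, and we compute $c_d$. This power law contrasts with the logarithmic law known under a constraint on the conserved energy. We also treat the endpoint $\delta=0$: up to symmetries, the only solutions that then fail to scatter are $W$ and the heteroclinic solution $W^-$.
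\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u+F(u)=0,\qquad F(u):=|u|^{p-1}u,\qquad p:=\tfrac{d+2}{d-2},
\end{equation}
in dimensions $d\geq5$. Its symmetries are the spacetime translations, the phase rotations, time reversal, and the rescalings $u\mapsto\lambda^{\frac{d-2}2}u(\lambda^2t,\lambda x)$. All of them preserve the conserved energy
$$
E(u):=\tfrac12\|\nabla u\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1}.
$$
We call $\|\nabla u\|_2^2$ the \emph{kinetic energy}.

\begin{definition}[Solution]
Let $I$ be an interval. A \emph{solution} is a function $u\in C(I;\dot H^1(\R^d))$ that belongs to $L^{2p}_{t,x}$ on compact subintervals and satisfies the Duhamel form of \eqref{nls}. Its \emph{scattering size} is
$$
S_I(u):=\int_I\int_{\R^d}|u(t,x)|^{\frac{2(d+2)}{d-2}}\,dx\,dt.
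$$
\end{definition}

A maximal-lifespan solution with finite scattering size is global and scatters in both time directions. The basic example with infinite scattering size is the stationary ground state
$$
W(x):=\Bigl(1+\tfrac{|x|^2}{d(d-2)}\Bigr)^{-\frac{d-2}2}.
$$
For $0<\delta<\|\nabla W\|_2^2$, let $\cS(\delta)$ be the supremum of $S_I(u)$ over all solutions that obey
$$
\sup_{t\in I}\|\nabla u(t)\|_2^2\leq\|\nabla W\|_2^2-\delta.
$$
The main theorem of Killip and Visan \cite{KV} can be stated as follows.

\begin{theorem}[Spacetime bounds, {\cite[Theorem~1.7]{KV}}]\label{T:KV}
If $d\geq5$, then $\cS(\delta)$ is finite.
\end{theorem}

The radial problem in dimensions three to five had been solved by Kenig and Merle \cite{KM}. Non-radial scattering below the ground state was later proved by Dodson \cite{Dodson} for $d=4$ and by Su and Zhao \cite{SZ3} for $d=3$; see also \cite{CH}.

Solutions with $E(u)=E(W)$ were classified in the radial case by Duyckaerts and Merle \cite{DM} and by Li and Zhang \cite{LZ}. They found a global solution $W^-$, with less kinetic energy than $W$, that scatters backward in time and converges to $W$ forward in time. Su and Zhao \cite{SZ} removed the radial assumption for $d\geq5$; see \cite{CW} for $d=3$. Their theorem, \cite[Corollary~1.9]{KV}, and the sharp Sobolev inequality together give the following statement.

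\begin{theorem}[Up to the energy of the ground state, \cite{KV,SZ}]\label{T:SZ}
Let $d\geq5$ and let $u$ be a maximal-lifespan solution with $E(u)\leq E(W)$ and $\|\nabla u(0)\|_2\leq\|\nabla W\|_2$. Then $u$ is global. Moreover, $S_\R(u)<\infty$ unless $u$ equals $W$ or $W^-$ up to symmetries.
\end{theorem}

The proof of Theorem~\ref{T:KV} is by compactness and gives no information about the size of $\cS(\delta)$. The closest quantitative work is that of Duyckaerts and Merle \cite{DMnorm}. They imposed the stronger constraint $E(u)\leq E(W)-\delta^2$ and showed that the largest scattering size then grows like $|\log\delta|$. Their paper treats the wave equation in dimensions three to five and sketches the argument for radial solutions to \eqref{nls}. Ma \cite{Ma} obtained an energy-subcritical analogue.

Our main result determines the optimal bound in Theorem~\ref{T:KV} to leading order. The growth is not logarithmic. To state the result, we define
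\begin{equation}\label{constants}
A:=\frac{(d-2)(d-4)}8\int_{\R^d}W^p\,dx,\quad
B:=\frac{\Gamma(\frac{d-2}4)}{4(4\pi)^{\frac{d-1}2}\Gamma(\frac d4)},\quad
\Theta:=A^2B.
\end{equation}

\begin{theorem}[Sharp spacetime bounds]\label{T:main}
For every $d\geq5$,
$$
\lim_{\delta\to0}\,\delta^{\frac2{d-2}}\cS(\delta)=2\,\Theta^{\frac2{d-2}}\int_{\R^d}W^{\frac{2(d+2)}{d-2}}\,dx.
$$
The limit is unchanged if the supremum is taken only over global radial solutions.
\end{theorem}

The same analysis applies at the endpoint excluded from Theorem~\ref{T:KV}, that is, under the hypothesis
\begin{equation}\label{weak}
\sup_{t\in I}\|\nabla u(t)\|_2\leq\|\nabla W\|_2.
\end{equation}
This allows energies above $E(W)$, where Theorem~\ref{T:SZ} does not apply. Let $\cS_*(\delta)$ be the supremum of $S_I(u)$ over all solutions that obey \eqref{weak} and $E(u)\geq E(W)+\delta$.

\begin{theorem}[Sharp bounds at the endpoint]\label{T:end}
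Let $d\geq5$. Then $\cS_*(\delta)<\infty$ for all $\delta>0$, and
$$
\lim_{\delta\to0}\,\delta^{\frac2{d-2}}\cS_*(\delta)=2\,(2\Theta)^{\frac2{d-2}}\int_{\R^d}W^{\frac{2(d+2)}{d-2}}\,dx.
$$
\end{theorem}

Together with Theorem~\ref{T:SZ}, this gives a classification that needs no hypothesis on the energy.

\begin{corollary}[Scattering]
Let $d\geq5$. Every maximal-lifespan solution obeying \eqref{weak} is global. It scatters in both time directions unless it equals $W$ or $W^-$ up to symmetries.
\end{corollary}

We use $W\in L^2(\R^d)$ throughout, and we make no claim in dimensions three and four.

\subsection{Outline of the proof of Theorems~\ref{T:main} and~\ref{T:end}}

The power law comes from the interaction of $W$ with a long, low wave. Let $\phi(\tau)=e^{i\tau\Delta}\phi_0$ and superimpose $R^{2-d}\phi(t/R^2,x/R)$ on the ground state. After $W$ has adjusted to this background, the kinetic energy is approximately
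\begin{equation}\label{heur}
\|\nabla W\|_2^2+R^{2-d}\bigl[2A\Re\phi(t/R^2,0)+\|\nabla\phi_0\|_2^2\bigr].
\end{equation}
The bracket can be negative for all $|t|\leq R^2$, and the best uniform upper bound that can be arranged is $-\Theta$. We will show that this picture is realized by true solutions and that no solution does better.

\begin{proposition}[Upper bounds]\label{P:upper}
Let $u_n$ be solutions on compact intervals $I_n$ with $\sup_{t\in I_n}\|\nabla u_n(t)\|_2^2\leq\|\nabla W\|_2^2-\delta_n$, where $\delta_n\geq0$. Write $S_{I_n}(u_n)=2T_n\|W\|_{2p}^{2p}$ and suppose that $T_n\to\infty$. Then
$$
\limsup_{n\to\infty}T_n^{\frac{d-2}2}\delta_n\leq\Theta\quad\text{and}\quad
\limsup_{n\to\infty}T_n^{\frac{d-2}2}\bigl[E(u_n)-E(W)\bigr]\leq2\Theta.
$$
\end{proposition}

\begin{proposition}[Lower bounds]\label{P:lower}
Fix $0<a<2$ and $0<\gamma<1$. For all sufficiently large $R$ there is a global radial solution $u$ with $S_\R(u)\geq2(1-\gamma)R^2\|W\|_{2p}^{2p}$ and
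\begin{align*}
\sup_{t\in\R}\|\nabla u(t)\|_2^2&\leq\|\nabla W\|_2^2-(1-\gamma)\,a(2-a)\Theta R^{2-d},\\
E(u)&\geq E(W)+(1-\gamma)\tfrac{a^2}2\Theta R^{2-d}.
\end{align*}
\end{proposition}

Proposition~\ref{P:upper}, applied on compact subintervals, gives the upper bounds in both theorems and the finiteness of $\cS_*$. Proposition~\ref{P:lower} gives the lower bounds: take $a=1$ for Theorem~\ref{T:main} and let $a\to2$ for Theorem~\ref{T:end}.

Proposition~\ref{P:upper} occupies Sections~\ref{S:reduct}--\ref{S:virial}. As in \cite{DMnorm}, we first use compactness and the threshold classification to confine the solution to a neighbourhood of the ground state. We then extract the free wave $\phi$ as a weak limit. Finally, a virial identity localized well inside $|x|=R$ yields a time-averaged inequality corresponding to \eqref{heur}. No dispersive estimate for the linearized flow is needed.

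Proposition~\ref{P:lower} occupies Sections~\ref{S:linear}--\ref{S:global}. Here \eqref{heur} is needed at every time, and the low regularity of $F$ is an obstacle: rough waves created at $|x|\sim R$ may focus at the origin. We therefore do not solve an initial-value problem. Instead we take the Fourier transform in time and integrate the oscillatory part of the equation outward in $|x|$. This selects data that cancel the incoming waves. The way in which a slowly varying background drives the phase and scale of $W$ is familiar from bubble constructions such as that of Jendrej \cite{Jendrej}.

\section{Notations and useful lemmas}

\subsection{Some notation}
We write $\|f\|:=\|\nabla f\|_2$, $\la f,g\ra:=\Re\int f\bar g\,dx$, and $\la r\ra:=(1+r^2)^{1/2}$. The real and imaginary parts of $f$ are $f_1$ and $f_2$. We fix a smooth radial $0\leq\chi\leq1$ that equals $1$ for $|x|\leq\frac12$ and vanishes for $|x|\geq1$, and we set $\chi_R:=\chi(\cdot/R)$. Whenever a large radius $R$ is in use,
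$$
\eps:=R^{-\frac{d-2}2},
$$
which is comparable to $\|(1-\chi_R)W\|$. Note that $\eps R^{3/2}\leq1$.

Let $\cW$ be the orbit of $W$ under the symmetries; distances to it are measured in $\dot H^1$. We define $\Lambda:=x\cdot\nabla+\frac{d-2}2$ and
\begin{gather*}
V:=W^{p-1},\quad \bV f:=V(pf_1+if_2),\quad L_+:=-\Delta-pV,\quad L_-:=-\Delta-V,\\
Q(f):=\la L_+f_1,f_1\ra+\la L_-f_2,f_2\ra.
\end{gather*}
The facts we need about these operators are collected in Appendix~\ref{A:W}. By Taylor's theorem,
\begin{equation}\label{taylor}
E(W+f)-E(W)=\tfrac12Q(f)+o(\|f\|^2)\quad\text{as }\|f\|\to0.
\end{equation}

We will use the following case of the stability theory; see \cite{TV} or \cite[Lemma~1.4]{KV}.

\begin{lemma}[Stability]\label{L:stab}
Suppose $u_n(0)\to W$ in $\dot H^1$ and fix $T>0$. For large $n$, the corresponding solutions exist on $[-T,T]$, and they converge there to $W$ in $L^\infty_t\dot H^1_x\cap L^{2p}_{t,x}$.
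\end{lemma}

\subsection{Virial identities}
For a smooth real vector field $X$, let $\cD_X:=X\cdot\nabla+\frac12\dv X$ and
$$
\cK_X(f):=\int\Re\bigl(\partial_jX_k\,\partial_j\bar f\,\partial_kf\bigr)-\tfrac14(\Delta\dv X)|f|^2-\tfrac1d(\dv X)|f|^{p+1}\,dx.
$$
Our fields will either have compact support or equal $x$ outside a compact set. For smooth decaying $f$ one has $\cK_X(f)=\la-\Delta f-F(f),\cD_Xf\ra$. Consequently,
\begin{equation}\label{KatW}
\cK_X(W)=0\quad\text{and}\quad\cK_X'(W)f=\la L_+f_1,\cD_XW\ra.
\end{equation}
If $X$ has compact support and $u$ is a solution, the usual virial identity reads
\begin{equation}\label{virial}
\partial_t\Im\int\bar u\,X\cdot\nabla u\,dx=2\cK_X(u).
\end{equation}
Given a solution $u$, we write
$$
D(t):=\|W\|^2-\|u(t)\|^2\quad\text{and}\quad\cE:=E(u)-E(W).
$$
As $E(W)=\frac1d\|W\|^2$, the field $X=x$ gives
\begin{equation}\label{Kx}
\cK_x(u)=\|u\|^2-\|u\|_{p+1}^{p+1}=\tfrac2{d-2}(D+d\cE).
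\end{equation}

\subsection{An extremal problem for free waves}
For $\phi_0\in\dot H^1$ and real $\mu\in C_c^\infty(\R)$, let $\phi_0^\mu:=\int\mu(\tau)e^{i\tau\Delta}\phi_0\,d\tau$. This function lies in $\dot H^k$ for all $k\geq1$, so it is bounded together with its derivatives.

\begin{lemma}[The constant $B$]\label{L:B}
{\rm(i)} For every $\eta>0$ there is a non-negative $\mu\in C_c^\infty(-1,1)$ with $\int\mu=1$ such that $|\phi_0^\mu(0)|^2\leq(B+\eta)\|\phi_0\|^2$ for all $\phi_0\in\dot H^1$.

{\rm(ii)} There are radial Schwartz functions $\psi_n$ such that $\|\psi_n\|^2\to B$ and $\Re[e^{i\tau\Delta}\psi_n](0)\to B$ uniformly for $|\tau|\leq1$.
\end{lemma}

\begin{proof}
Let $\tilde\mu(\omega):=\int e^{-i\omega\tau}\mu(\tau)\,d\tau$ and $\beta:=\frac{d-4}4$. By Plancherel and Cauchy--Schwarz, $|\phi_0^\mu(0)|^2\leq[\mu,\mu]\,\|\phi_0\|^2$, where
$$
[\mu,\varphi]:=\frac1{(2\pi)^d}\Re\int_{\R^d}\tilde\mu(|\xi|^2)\overline{\tilde\varphi(|\xi|^2)}\,\frac{d\xi}{|\xi|^2}
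=\frac{\pi|\mathbb S^{d-1}|}{2(2\pi)^d}\int_\R\mu\,|\partial_\tau|^{2\beta}\varphi\,d\tau.
$$
Getoor's formula \cite{Getoor} states that $|\partial_\tau|^{2\beta}(1-\tau^2)_+^\beta=\Gamma(2\beta+1)$ on $(-1,1)$ for $0<\beta<1$. It extends to all $\beta>0$, because both sides are analytic in $\beta$ once they are paired with a test function. Set
$$
\mu_*(\tau):=\frac{\Gamma(\frac{d+2}4)}{\sqrt\pi\,\Gamma(\frac d4)}\,(1-\tau^2)_+^\beta.
$$
Then $\int\mu_*=1$. Using $|\mathbb S^{d-1}|\,\Gamma(2\beta+1)=4\pi^{d/2}/(d-2)$, we find
\begin{equation}\label{getoor}
[\mu,\mu_*]=B\int\mu\quad\text{for all }\mu\in C_c^\infty(-1,1).
\end{equation}
Contracting and mollifying $\mu_*$ produces admissible functions $\mu$ that converge to $\mu_*$ in $H^\beta(\R)$. Thus $[\mu_*,\mu_*]=B$, and (i) follows.

For (ii), define $\psi$ through its unitary Fourier transform $(2\pi)^{-d/2}|\xi|^{-2}\tilde\mu_*(|\xi|^2)$. Then $\|\psi\|^2=B$ and $\Re\psi^\mu(0)=[\mu,\mu_*]$. Take for $\mu$ an approximate identity supported in $(-\eta,\eta)$. By \eqref{getoor}, $\Re[e^{i\tau\Delta}\psi^\mu](0)=B$ for $|\tau|\leq1-\eta$. The function $\psi^\mu(\sqrt{1-\eta}\,x)$ has the same property for $|\tau|\leq1$, and it tends to $\psi$ in $\dot H^1$ as $\eta\to0$. Its Fourier transform is integrable and is smooth away from the origin. A smooth truncation to a large annulus in frequency completes the proof.
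\end{proof}

\section{Reduction to solutions near the ground state}\label{S:reduct}

\subsection{Convergence to the ground state}

\begin{proposition}\label{P:toW}
Let $u_n$ be solutions on intervals $I_n$ that obey \eqref{weak}. Suppose that the scattering size of $u_n$ tends to infinity on each side of $t_n\in I_n$. Then $\dist(u_n(t_n),\cW)\to0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:KV}, the critical kinetic energy $E_c$ of \cite[\S3]{KV} equals $\|W\|^2$, and $\sup_t\|u_n(t)\|^2\to E_c$. Under these hypotheses, \cite[Proposition~3.1]{KV} asserts that a subsequence of $u_n(t_n)$ converges in $\dot H^1$ modulo symmetries. Let $u$ be the maximal-lifespan solution whose initial datum is the limit. As shown in \cite[\S3.2]{KV}, it obeys \eqref{weak}, has infinite scattering size in both time directions, and is almost periodic (its orbit is precompact modulo symmetries). If $E(u)\leq E(W)$, then Theorem~\ref{T:SZ} gives $u(0)\in\cW$, as required.

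Suppose instead that $E(u)>E(W)$. The construction in \cite[\S4]{KV} uses only almost periodicity. As a limit of rescaled translates of $u$, it produces an almost periodic solution $\tilde u$ that is a finite-time blowup solution, a low-to-high cascade, or a soliton. This solution obeys \eqref{weak} and has the same energy as $u$. By Theorem~\ref{T:KV}, it has minimal kinetic energy among solutions with infinite scattering size.

The first two scenarios are excluded by \cite[Theorems~5.1 and~7.1]{KV}, whose proofs require only that the kinetic energy be bounded. The soliton is excluded by \cite[Theorem~8.4]{KV}. Apart from minimality, that proof uses the size of the kinetic energy just once, to obtain $\inf_t\cK_x(\tilde u(t))>0$. In our situation this follows from \eqref{Kx}, since $D\geq0$ and $\cE>0$. Thus $E(u)>E(W)$ is impossible.
\end{proof}

\subsection{Modulation}
Let $Y_j:=\chi_\ell\,x_jW$ and $\kappa:=-\la\partial_1W,Y_1\ra$. As $\ell\to\infty$, we have $Y_j\to x_jW$ in $\dot H^1$, and both $2\kappa$ and $\la L_-Y_j,Y_j\ra$ tend to $\la L_-(x_jW),x_jW\ra=\|W\|_2^2$. By parity, each of the families $\{Y_j\}$ and $\{x_jW\}$ is orthogonal for the non-negative form $L_-$. By the Cauchy--Schwarz and Bessel inequalities, we may therefore fix $\ell=\ell(d)$ so that
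\begin{equation}\label{bessel}
\frac1{2\kappa}\sum_{j=1}^d\la L_-f,Y_j\ra\la L_-f,x_jW\ra\leq\frac{d-1}{d-2}\la L_-f,f\ra\quad\text{for all real }f\in\dot H^1.
\end{equation}

Let $u$ be a solution that stays sufficiently close to $\cW$. The implicit function theorem provides $C^1$ parameters $\theta(t)$, $\lambda(t)$, $x(t)$ such that
$$
u(t,x)=e^{i\theta}\lambda^{-\frac{d-2}2}[W+v]\bigl(s,\tfrac{x-x(t)}\lambda\bigr),\qquad\tfrac{ds}{dt}=\lambda^{-2},
$$
with $\|v\|\lesssim\dist(u,\cW)$ and
\begin{equation}\label{orth}
\int v\,\chi W\,dx=0,\qquad\la v_1,Y_j\ra=0\quad(1\leq j\leq d).
\end{equation}
Set $m_1:=\lambda_s/\lambda$, $m_2:=-\theta_s$, and $b:=x_s/\lambda$. Then
\begin{equation}\label{veq}
\begin{aligned}
\partial_sv_1&=L_-v_2+m_1\Lambda W+b\cdot\nabla W+N_1,\\
\partial_sv_2&=-L_+v_1+m_2W+N_2,
\end{aligned}
\end{equation}
where
$$
N:=i\bigl[F(W+v)-F(W)-\bV v\bigr]+(m_1\Lambda+im_2+b\cdot\nabla)v.
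$$
The expression in square brackets is $O(W^{p-2}|v|^2)$, plus $O(|v|^p)$ when $d=5$. Its norm in $L^1(W\,dx)$ is therefore $O(\|v\|^2)$. Differentiating \eqref{orth} now gives
\begin{equation}\label{mod}
|m_1|+|m_2|+|b|\lesssim\|v\|\quad\text{and}\quad b_j=\kappa^{-1}\la L_-v_2,Y_j\ra+O(\|v\|^2).
\end{equation}
For $r\geq1$, H\"older's and Sobolev's inequalities show that
\begin{equation}\label{ball}
\int_{|x|\leq r}|v|+\la x\ra|\nabla v|\,dx\lesssim r^{\frac{d+2}2}\|v\|.
\end{equation}
Summing over dyadic shells, we deduce
\begin{gather}
\int_{|x|\leq r}W|v|\,dx\lesssim r^{1/2}\|v\|,\qquad\int_{|x|\leq r}W|N|\,dx\lesssim r^{1/2}\|v\|^2,\label{WN}\\
\int_{|x|\leq r}|N|\,dx\lesssim r^{d-2}\|v\|^2\quad\text{if }d\geq6.\label{N6}
\end{gather}

Assume now that \eqref{weak} holds, and let $\alpha:=-\la W^p,v_1\ra$. Expanding $\|W+v\|^2$ gives
\begin{equation}\label{alpha}
2\alpha=D+\|v\|^2\geq0.
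\end{equation}
Writing $\cE_+:=\max\{\cE,0\}$, we obtain from \eqref{taylor} and \eqref{coercive} that
\begin{equation}\label{vsize}
\|v\|\lesssim\cE_+^{1/2}+\alpha.
\end{equation}

\begin{lemma}[Size of the remainder]\label{L:decay}
Suppose that $u$ obeys \eqref{weak} and stays sufficiently close to $\cW$ for $|s|\leq T$. Then there is $c=c(d)>0$ such that
$$
\|v(s)\|\lesssim\cE_+^{1/2}+e^{-c(T-|s|)}\quad\text{for }|s|\leq T-1.
$$
\end{lemma}

\begin{proof}
Let $\psi:=\cD_XW$ with $X=\chi_\rho x$, and let $y:=-\la v_2,\psi\ra$. As $\cD_X$ is antisymmetric, $\la\psi,W\ra=0$. Hence $y_s=\la L_+v_1,\psi\ra+O_\rho(\|v\|^2)$. As $\rho\to\infty$, we have $\psi\to W+\Lambda W$ in $\dot H^1$, and $\la L_+v_1,W+\Lambda W\ra=(p-1)\alpha$. Fixing $\rho$ large and using \eqref{vsize}, we get
$$
y_s\geq c\|v\|-C\cE_+^{1/2}\quad\text{and}\quad|y|\lesssim\|v\|\lesssim1.
$$
If $y$ exceeds a large multiple of $\cE_+^{1/2}$, it therefore grows exponentially forward in time. The same holds for $-y$ backward in time. So $|y|$ obeys the claimed bound. Integrating the differential inequality, we see that $\int_s^{s+1}\|v\|$ obeys it too. Finally, \eqref{veq} gives $|\alpha_s|\lesssim\|v\|$, whence $\alpha(s)\lesssim\int_s^{s+1}\|v\|$. The lemma now follows from \eqref{vsize}.
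\end{proof}

\subsection{Proof of Proposition~\ref{P:upper}}
The next two sections establish the following result.

\begin{proposition}[The key inequality]\label{P:key}
Let $R_n\to\infty$ and $\eps_n:=R_n^{-(d-2)/2}$. Let $u_n$ be solutions, decomposed as above, such that $\|v_n\|\lesssim\eps_n$ and $D_n\geq\delta_n\geq0$ for $|s|\leq R_n^2$. Then
$$
\limsup_{n\to\infty}\eps_n^{-2}\delta_n\leq\Theta\quad\text{and}\quad\limsup_{n\to\infty}\eps_n^{-2}\cE_n\leq2\Theta.
$$
\end{proposition}

Let us deduce Proposition~\ref{P:upper}. From each end of $I_n$, remove an interval on which the scattering size is $\sqrt{T_n}$. By Proposition~\ref{P:toW}, $\dist(u_n,\cW)\to0$ uniformly on the interval that remains. In particular, $\cE_n\to0$. Let this interval correspond to $|s|\leq T_n'$. By \eqref{mod} and Lemma~\ref{L:stab}, every unit interval in $s$ carries scattering size $\|W\|_{2p}^{2p}+o(1)$. Hence $T_n'/T_n\to1$. Define
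$$
R_n^2:=\min\Bigl\{T_n'-\sqrt{T_n'},\ \bigl(3\Theta/\cE_n\bigr)^{\frac2{d-2}}\Bigr\},
$$
omitting the second entry if $\cE_n\leq0$. Then $R_n\to\infty$, and Lemma~\ref{L:decay} verifies the hypotheses of Proposition~\ref{P:key}. The resulting bound on $\cE_n$ shows that for large $n$ the minimum is not attained by the second entry. Thus $R_n^2/T_n\to1$, and Proposition~\ref{P:upper} follows.\qed

\section{The radiation}

In this section and the next, we assume the hypotheses of Proposition~\ref{P:key} and usually omit the index $n$. By symmetry, we may take $t=0$, $\theta=0$, $\lambda=1$, and $x=0$ at $s=0$.

\begin{lemma}[Control over the parameters]\label{L:drift}
For $|s|\leq R^2$,
$$
|\lambda-1|+|\theta|+R^{-1}|x(t)|+R^{-2}|t-s|\lesssim\eps R=o(1).
$$
\end{lemma}

\begin{proof}
Pair the first equation in \eqref{veq} with $\chi_RW$. Since $L_-W=0$, we have $\la L_-v_2,\chi_RW\ra=O(\eps^2)$. By \eqref{WN},
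$$
\partial_s\la v_1,\chi_RW\ra=m_1\la\Lambda W,\chi_RW\ra+O(\eps^2R^{1/2}).
$$
The coefficient of $m_1$ tends to $-\|W\|_2^2$. Integrating and using \eqref{WN} again, we find $|\log\lambda|\lesssim\eps R^{1/2}+\eps^2R^{5/2}\lesssim\eps R$. Pairing the second equation with $\chi_R\Lambda W$ bounds $\theta$ in the same way. The remaining claims follow from $|b|\lesssim\eps$ and $dt=\lambda^2ds$.
\end{proof}

Let $G(y):=\lim_{R\to\infty}R^{d-2}W(Ry)$. This is a multiple of $|y|^{2-d}$, and $-\Delta G$ is $\|W\|_p^p$ times the Dirac mass at the origin.

\begin{lemma}[The outer limit]\label{L:outer}
Along a subsequence, the functions $R^{d-2}v(R^2\tau,Ry)$ converge weak-$*$ in $L^\infty((-1,1);\dot H^1)$ to a free wave $\phi(\tau)=e^{i\tau\Delta}\phi_0$.
\end{lemma}

\begin{proof}
These functions are bounded in the stated space, so a subsequence has a limit $\phi$. Let $\Phi(\tau,y):=R^{d-2}u(R^2\tau,Ry)$, which solves
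$$
i\Phi_\tau+\Delta\Phi=-R^{-2}F(\Phi).
$$
By Lemma~\ref{L:drift}, on compact subsets of $\{|\tau|<1,\ y\neq0\}$ the functions $\Phi$ are bounded in $L^{p+1}$ and converge weakly to $G+\phi$. Hence $\phi$ solves the free equation away from $y=0$. If $\psi$ is any test function, then $(1-\chi_\eta)\psi\to\psi$ in $H^1_y$ as $\eta\to0$, and likewise for $\psi_\tau$. So the equation also holds across $y=0$.
\end{proof}

We also need to know that time averages of $v$ are not much larger near the origin than at $|x|\sim R$. For $\varphi\in C_c^\infty(-1,1)$, let $w^\varphi$ be the spherical mean of $\int\varphi(\tau)v(R^2\tau)\,d\tau$.

\begin{lemma}[The interior bound]\label{L:inner}
For $\beta=\frac32$ and every $\varphi\in C_c^\infty(-1,1)$,
\begin{equation}\label{Hbeta}
\int_{|x|\leq r}|w^\varphi|\,dx\lesssim_\varphi\eps^2(R/r)^\beta r^d\quad\text{for }1\leq r\leq R.
\end{equation}
\end{lemma}

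\begin{proof}
By \eqref{ball}, the estimate holds for all $\beta\geq\frac{d-2}2$. This settles $d=5$. For $d\geq6$, it suffices to show that if $0<\beta<\frac{d-2}2$ and \eqref{Hbeta} holds for all $\varphi$ with exponent $\beta+2$, then it holds with exponent $\beta$. Note that $\beta\leq d-4$.

Let $Z_+:=\Lambda W$ and $Z_-:=W$. Let $w$ be the real part of $w^\varphi$ when the sign is $+$ and its imaginary part when the sign is $-$. We average \eqref{veq}, noting that $b\cdot\nabla W$ has vanishing spherical mean. The result is
$$
L_\pm w=g:=f+\bar mZ_\mp,
$$
where $\bar m$ is a constant and $f$ is a sum of components of $R^{-2}w^{\varphi'}$ and of the average of $N$. By the inductive hypothesis and \eqref{N6},
\begin{equation}\label{fbound}
\int_{|x|\leq r}|f|\,dx\lesssim\eps^2(R/r)^\beta r^{d-2}\quad\text{for }1\leq r\leq R.
\end{equation}
As $L_\pm Z_\pm=0$, we also have
\begin{equation}\label{solv}
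\la g,\chi_RZ_\pm\ra=\la L_\pm w,(\chi_R-1)Z_\pm\ra=O(\eps^2).
\end{equation}
Since $\la Z_+,Z_-\ra\neq0$, these two estimates imply $|\bar m|\lesssim\eps^2R^\beta$. Because $\beta\leq d-4$, it follows that $g$ satisfies \eqref{fbound} as well. We now use \eqref{solv} to replace an integral over a ball by one over its complement:
$$
\Bigl|\int_{|x|\leq r}Z_\pm g\,dx\Bigr|\lesssim\eps^2+\int_{r/2\leq|x|\leq R}W|g|\,dx\lesssim\eps^2R^\beta\la r\ra^{-\beta}\quad\text{for }0<r\leq R.
$$
Substituting these bounds into \eqref{voc}, we obtain a constant $c$ with
$$
|w(r)-cZ_\pm(r)|\lesssim\eps^2R^\beta\bigl(r^{-\beta}+r^{2-d}\bigr)\quad\text{for }0<r\leq R.
$$
By \eqref{orth}, $\la w,\chi W\ra=0$, while $\la Z_\pm,\chi W\ra>0$. Hence $|c|\lesssim\eps^2R^\beta$, and \eqref{Hbeta} follows by integration.
\end{proof}

\section{The virial argument}\label{S:virial}

In this section we prove Proposition~\ref{P:key}. We may work along a subsequence on which Lemma~\ref{L:outer} holds.

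Fix a small $\sigma>0$. Choose a smooth radial $0\leq\zeta_0\leq1$ that equals $1$ near the origin, vanishes for $|y|\geq\sigma$, and obeys $|y|^j|\nabla^j\zeta_0|\leq\sigma$ for $1\leq j\leq3$. A slowly varying function of $\log|y|$ will do. Define
$$
M(t):=\Im\int\zeta_0^2\bigl(\tfrac{x-x(t)}R\bigr)\,\bar u\,(x-x(t))\cdot\nabla u\,dx.
$$
With $U:=W+v$, $\zeta:=\zeta_0(\lambda\,\cdot/R)$, and $X:=\zeta^2x$, this reads $M=\lambda^2\Im\int\bar U\,X\cdot\nabla U\,dx$. By \eqref{virial},
\begin{equation}\label{Mprime}
\tfrac12\partial_tM=\cK_X(U)-\tfrac12\,b\cdot P,\quad\text{where}\quad P_j:=\Im\int\bar U\,\partial_jX_k\,\partial_kU\,dx.
\end{equation}
Below, implicit constants do not depend on $\sigma$. The symbol $o(\cdot)$ refers to $n\to\infty$ with $\sigma$ fixed and is uniform in time. We write $\err$ for any quantity of size $O(\sigma\eps^2)+o(\eps^2)$.

\subsection{A pointwise inequality}
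Let
\begin{gather*}
K_{\rm out}:=\int(1-\zeta^2)|\nabla v|^2\,dx,\qquad K_{\rm in}:=\la L_-(\zeta v_2),\zeta v_2\ra\geq0,\\
\mathcal B:=\la\nabla v_1,\nabla\cD_{x-X}W\ra.
\end{gather*}

\begin{lemma}\label{L:point}
For $|s|\leq R^2$,
$$
\tfrac{d-2}4\partial_tM+\tfrac{d-2}2\mathcal B\geq(1-o(1))\delta+\tfrac12K_{\rm out}+\max\bigl\{\cE,\tfrac12K_{\rm out}\bigr\}+\err.
$$
\end{lemma}

\begin{proof}
On the support of $x-X$ we have $|x|\geq c(\sigma)R$. There $W$ and $v$ have $L^{p+1}$ norm at most $C(\sigma)\eps$, so all terms of degree $p+1$ are $o(\eps^2)$. We expand $\cK_{x-X}$ about $W$ using \eqref{KatW}, and we estimate the terms containing derivatives of $\zeta$ by Hardy's inequality. This gives $\cK_{x-X}(U)=\mathcal B+K_{\rm out}+\err$. By \eqref{Kx},
\begin{equation}\label{KX}
\cK_X(U)=\tfrac2{d-2}(D+d\cE)-\mathcal B-K_{\rm out}+\err.
\end{equation}

The part of $P$ that is quadratic in $v$ is $O(R\eps^2)=o(\eps)$. Since $W\in L^2$ and $\nabla W\in L^{2d/(d+2)}$, we may remove the cutoff from the linear part at a cost of $o(\eps)$. Hence
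$$
P_j=-2\la v_2,\partial_jW\ra+o(\eps)=\la L_-(\zeta v_2),x_jW\ra+o(\eps).
$$
Similarly, \eqref{mod} gives $b_j=\kappa^{-1}\la L_-(\zeta v_2),Y_j\ra+o(\eps)$. By \eqref{bessel},
\begin{equation}\label{bP}
\tfrac12\,b\cdot P\leq\tfrac{d-1}{d-2}K_{\rm in}+\err.
\end{equation}

Next, \eqref{taylor} and Hardy's inequality give $2\cE=Q(\zeta v)+K_{\rm out}+\err$. By \eqref{nonneg}, $Q(\zeta v)\geq K_{\rm in}-C\alpha^2+\err$. By \eqref{alpha}, $\alpha^2\lesssim\eps\alpha\lesssim\eps D+\eps^3$. Therefore
\begin{equation}\label{split}
K_{\rm in}+K_{\rm out}\leq2\cE+C\eps D+\err.
\end{equation}
We insert \eqref{KX} and \eqref{bP} into \eqref{Mprime}, and we eliminate $K_{\rm in}$ by \eqref{split}. This yields
$$
\tfrac{d-2}4\partial_tM+\tfrac{d-2}2\mathcal B\geq(1-C\eps)D+\cE+\tfrac12K_{\rm out}+\err.
$$
By \eqref{split} again, $\cE$ may be replaced here by $\frac12K_{\rm out}$ after enlarging $C$. As $D\geq\delta$, the lemma follows.
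\end{proof}

\subsection{Averaging in time}
Fix a non-negative $\mu\in C_c^\infty(-1,1)$ with $\int\mu=1$, and let $\overline f:=R^{-2}\int\mu(t/R^2)f\,dt$. Implicit constants may now depend on $\mu$. We average each term in Lemma~\ref{L:point}.

First, $\overline{\partial_tM}=-R^{-4}\int\mu'(t/R^2)M\,dt$. By Hardy's inequality,
$$
M=-2\lambda^2\la v_2,\cD_XW\ra+O(\sigma^2R^2\eps^2).
$$
The function $\cD_XW$ is radial, is $O(W)$, and vanishes for $|x|\geq2\sigma R$. In the contribution of the linear term, we replace $t$ by $s$ and $\lambda$ by $1$, also inside $X$. By Lemma~\ref{L:drift} and \eqref{WN}, this changes $\overline{\partial_tM}$ by $O(R^{-2}\cdot\eps R\cdot\eps R^{1/2})=o(\eps^2)$. Lemma~\ref{L:inner} and a dyadic summation now give
\begin{equation}\label{avM}
\bigl|\overline{\partial_tM}\bigr|\lesssim R^{-2}\int_{|x|\leq\sigma R}W|w^{\mu'}|\,dx+\sigma^2\eps^2+o(\eps^2)\lesssim\sigma^{1/2}\eps^2+o(\eps^2).
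\end{equation}

Second, $R^{d-2}[\cD_{x-X}W](Ry)$ converges in $\dot H^1$, uniformly in time, to $G_\sigma:=\cD_{(1-\zeta_0^2)y}G$. This function equals $-\frac{d-4}2G$ for $|y|\geq\sigma$ and obeys $|\nabla G_\sigma|\lesssim|y|^{1-d}$. As $\nabla\phi_0^\mu$ is bounded, Lemmas~\ref{L:drift} and~\ref{L:outer} give
\begin{equation}\label{avB}
\begin{aligned}
\lim_{n\to\infty}\tfrac{d-2}2\eps^{-2}\overline{\mathcal B}&=-\tfrac{(d-2)(d-4)}4\la\nabla\phi_0^\mu,\nabla G\ra+O(\sigma)\\
&=-2A\Re\phi_0^\mu(0)+O(\sigma).
\end{aligned}
\end{equation}

Third, by weak lower semicontinuity,
\begin{equation}\label{avK}
\liminf_{n\to\infty}\eps^{-2}\overline{K_{\rm out}}\geq\int\mu(\tau)\int_{|y|\geq2\sigma}|\nabla\phi(\tau,y)|^2\,dy\,d\tau.
\end{equation}
The right-hand side tends to $\|\phi_0\|^2$ as $\sigma\to0$.

We combine Lemma~\ref{L:point} with \eqref{avM}--\eqref{avK}, send $\sigma\to0$, and then choose $\mu$ by Lemma~\ref{L:B}(i). The result is
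\begin{align*}
\limsup_{n\to\infty}\eps^{-2}\delta&\leq2\sqrt\Theta\,\|\phi_0\|-\|\phi_0\|^2\leq\Theta,\\
\limsup_{n\to\infty}\eps^{-2}\cE&\leq2\sqrt\Theta\,\|\phi_0\|-\tfrac12\|\phi_0\|^2\leq2\Theta.
\end{align*}
This proves Proposition~\ref{P:key}, and with it Proposition~\ref{P:upper}.\qed

\section{The linearized equation}\label{S:linear}

We turn to Proposition~\ref{P:lower}. From now on all functions are radial, $r=|x|$, and $I=[-R^2,R^2]$. For functions of time we set
$$
|f|_0:=R^{-1}\|f\|_{L^2_t}\quad\text{and}\quad|f|_1:=|f|_0+R^2|f_t|_0,
$$
so that $\sup_t|f|\lesssim|f|_1$. For $j=0,1$, we define
\begin{align*}
\|w\|_{\cX_j}&:=\sup_{r>0}\,\la r/R\ra^{\frac{d-1}2}|w(\cdot,r)|_j,\\
\|f\|_{\cN_j}&:=\int_0^\infty r\la r/R\ra^{\frac{d-3}2}|f(\cdot,r)|_j\,dr.
\end{align*}
For $w:I\times\R^d\to\C$ and $m:I\to\R^2$, let
$$
\cP(w,m):=iw_t+\Delta w+\chi_R\bigl[\bV w+im_1\Lambda W-m_2W\bigr].
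$$

\begin{proposition}[A right inverse]\label{P:linear}
For large $R$, there is a real-linear map $f\mapsto(w,m)$ such that $\cP(w,m)=f$ on $I\times\R^d$ and, uniformly in $R$,
$$
\|w\|_{\cX_j}+|m|_j\lesssim\|f\|_{\cN_j}\quad(j=0,1),\qquad\|w\|_{C(I;\dot H^1)}\lesssim\eps^{-1}\|f\|_{\cN_1}.
$$
\end{proposition}

\subsection{A single time frequency}
Let $\hat w(\omega):=\int e^{i\omega t}w\,dt$. At the frequency $\omega=k^2>0$, the equation $\cP(w,m)=f$ and its complex conjugate become a system for $z=(z^+,z^-):=(\hat w,\hat{\bar w})$ and $q:=\hat m\in\C^2$:
\begin{gather}
(\Delta\pm k^2)z^\pm+\chi_R\,\Pi^\pm(z,q)=h^\pm,\label{system}\\
\Pi^\pm(z,q):=V\bigl(\tfrac{p+1}2z^\pm+\tfrac{p-1}2z^\mp\bigr)\pm iq_1\Lambda W-q_2W.\notag
\end{gather}

\begin{lemma}\label{L:ode}
For large $R$ and every $k>0$, the system \eqref{system} has a solution, linear in $h$ and measurable in $k$, such that
$$
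|q|+\la r/R\ra^{\frac{d-1}2}\Bigl(|z|+\frac{r|z_r|}{\la kr\ra}\Bigr)\lesssim\min\{1,kR\}^{-\frac{d-1}2}\int_0^\infty\rho\la\rho/R\ra^{\frac{d-3}2}|h(\rho)|\,d\rho.
$$
\end{lemma}

\begin{proof}
Let $\nu:=\frac{d-2}2$. We invert $\Delta+k^2$ by integrating outward from the origin, and we invert $\Delta-k^2$ by its decaying Green's function. With respect to $d\rho$, the kernels are given in terms of Bessel functions by
\begin{align*}
\cG_k^+(r,\rho)&=\tfrac\pi2\rho(\rho/r)^\nu\bigl[J_\nu(k\rho)Y_\nu(kr)-Y_\nu(k\rho)J_\nu(kr)\bigr]1_{\rho<r},\\
\cG_k^-(r,\rho)&=-\rho(\rho/r)^\nu I_\nu(k\min\{r,\rho\})K_\nu(k\max\{r,\rho\}).
\end{align*}
Let $j_k$ be the regular solution of $(\Delta+k^2)j_k=0$ with $j_k(0)=1$. All three extend continuously to $k=0$. The standard asymptotics of Bessel functions at zero and at infinity give
\begin{equation}\label{kernel}
\begin{gathered}
|\cG_k^\pm|+\frac{r|\partial_r\cG_k^\pm|}{\la kr\ra}\lesssim\frac\rho{\la k\rho\ra}\min\Bigl\{1,\frac{\la k\rho\ra}{\la kr\ra}\Bigr\}^{\frac{d-1}2},\\
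|j_k|+\frac{r|j_k'|}{\la kr\ra}\lesssim\la kr\ra^{-\frac{d-1}2}.
\end{gathered}
\end{equation}
In particular, $\cG_k:=\cG_k^+\oplus\cG_k^-$ maps $L^1(\rho\,d\rho)$ to bounded continuous functions, uniformly in $k$.

Let $\mathcal C$ be the space of continuous $z:[0,\infty)\to\C^2$ that are $o(r^{1/2})$ at infinity, with norm $\sup\la r\ra^{-1/2}|z|$. As $d\geq5$, the map $\Pi$ is bounded from $\mathcal C\times\C^2$ to $L^1(\rho\,d\rho)$. Define $T_k:\mathcal C\times\C^2\times\C\to\mathcal C$ by
$$
T_k(z,q,c):=z+\cG_k\Pi(z,q)-c\,(j_k,0).
$$
By \eqref{kernel} and Arzel\`a--Ascoli, $\cG_k\Pi$ is compact. So $T_k$ is Fredholm of index three. By dominated convergence, $T_k$ is norm-continuous in $k\in[0,\infty)$, and $\|\cG_k\Pi\|\to0$ as $k\to\infty$.

We claim that every $T_k$ is onto. If $T_k(z,q,c)=0$, then $c=z^+(0)$, and $(z,q)$ is a regular solution of
\begin{equation}\label{homog}
(\Delta\pm k^2)z^\pm+\Pi^\pm(z,q)=0.
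\end{equation}
Moreover, $z^-\to0$ at infinity, because $\cG_k^-(r,\rho)\to0$ as $r\to\infty$. The regular solutions of \eqref{homog} are parametrized by $(z(0),q)\in\C^4$, and at least one of them has $z^-\not\to0$. For $k=0$, take $z^\pm=1+H_+$ and $q=(0,-\gamma_+)$ from Lemma~\ref{L:H}. For $k>0$, take $z^\pm=y_1\pm y_2$ from Lemma~\ref{L:grow}, with $q=0$. Thus the kernel of $T_k$ has dimension at most three, which proves the claim.

A right inverse of $T_k$ can be perturbed by a Neumann series to a right inverse of any nearby operator. Using compactness for bounded $k$ and the smallness of $\cG_k\Pi$ for large $k$, we obtain right inverses that are uniformly bounded and piecewise continuous in $k$. The same holds with $\chi_R\Pi$ in place of $\Pi$, since $\cG_k(1-\chi_R)\Pi\to0$ as $R\to\infty$, uniformly in $k$.

Applying these right inverses to $\cG_kh$, we obtain a solution of \eqref{system} of the form
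$$
z=c\,(j_k,0)+\cG_k\bigl[h-\chi_R\Pi(z,q)\bigr]\quad\text{with}\quad\|z\|_{\mathcal C}+|q|+|c|\lesssim\int_0^\infty\rho|h|\,d\rho.
$$
The right-hand sides of \eqref{kernel} are non-increasing in $k$, so we may replace $k$ in them by $\min\{k,1/R\}$. The first is then at most
$$
\min\{1,kR\}^{-\frac{d-1}2}\la r/R\ra^{-\frac{d-1}2}\,\rho\la\rho/R\ra^{\frac{d-3}2},
$$
and the second is at most the product of the first two factors. As $\la\rho/R\ra\sim1$ on the support of $\chi_R$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:linear}}
Extend $f$ by reflection and a smooth cutoff to a function supported in $|t|\leq2R^2$. Then apply $(1-\mathsf T)^d$, where $\mathsf T$ is translation by $4R^2$ in time. This does not change $f$ on $I$, and it multiplies $\hat f(\pm k^2)$ by a factor of size $O(\min\{1,kR\}^{2d})$. That factor absorbs the loss in Lemma~\ref{L:ode}.

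We solve \eqref{system} with $h=(\hat f,\hat{\bar f})(k^2)$ for each $k>0$. This determines $w$ and a real $m$ on the whole time axis. By Plancherel's theorem and Minkowski's inequality, the bounds on $\|w\|_{\cX_j}+|m|_j$ hold, with norms taken over $t\in\R$. For $\rho\geq R$ we have $\la k\rho\ra/\rho\lesssim R^{-1}\la R^2k^2\ra$, and so also
$$
|w_r(\cdot,\rho)|_0\lesssim R^{-1}(\rho/R)^{-\frac{d-1}2}\|f\|_{\cN_1}.
$$
Furthermore, $f^\sharp:=iw_t+\Delta w$ obeys $\|f^\sharp\|_{\cN_0}\lesssim\|f\|_{\cN_0}$.

It remains to bound the kinetic energy. First restrict $k$ to a compact subset of $(0,\infty)$. Then $w$ is smooth in time, and $\nabla w(t)\to0$ in $L^2_{\rm loc}$ as $t\to-\infty$ by the Riemann--Lebesgue lemma. We multiply the equation by $\bar w_t$, take the real part, and integrate over $(-\infty,t]\times\{|x|\leq\rho\}$. For $\rho\geq R$, this gives
\begin{align*}
\int_{|x|\leq\rho}|\nabla w(t)|^2\,dx&\lesssim\rho^{d-1}|w(\cdot,\rho)|_1|w_r(\cdot,\rho)|_0+\int_0^\rho|w(\cdot,r)|_1|f^\sharp(\cdot,r)|_0\,r^{d-1}\,dr\\
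&\lesssim R^{d-2}\|f\|_{\cN_1}^2.
\end{align*}
Sending $\rho\to\infty$ yields the required bound. The same argument applies to $w_t$, so $w$ is continuous with values in $\dot H^1$. Finally, the estimate applied to differences shows, by dominated convergence, that these functions converge in $C(I;\dot H^1)$ as the restriction on $k$ is removed.\qed

\section{Long-lived solutions}

We can now justify \eqref{heur}.

\begin{proposition}\label{P:local}
Let $\phi_0$ be a radial Schwartz function and $\phi(\tau):=e^{i\tau\Delta}\phi_0$. For large $R$ there is a radial solution $u$ on $I=[-R^2,R^2]$ such that, uniformly in $t\in I$,
\begin{gather}
\|u(t)\|^2=\|W\|^2+\eps^2\bigl[2A\Re\phi(t/R^2,0)+\|\phi_0\|^2+o(1)\bigr],\label{kin}\\
E(u)=E(W)+\eps^2\bigl[\tfrac12\|\phi_0\|^2+o(1)\bigr],\label{ener}\\
\|u(t)-W\|\lesssim\eps+R^{4-d},\qquad\|u(t)-W\|_{L^{2p}\cap L^\infty}=o(1).\label{close}
\end{gather}
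\end{proposition}

\begin{proof}
Implicit constants may depend on $\phi_0$. For $g\in\R^2$, let
$$
W_g(x):=e^{\frac{d-2}2g_1+ig_2}W(e^{g_1}x)\quad\text{and}\quad\widetilde W:=W+\chi_R(W_g-W).
$$
We seek $u=\widetilde W+v$ with $g(t)=\int_0^tm$. Equation \eqref{nls} becomes $\cP(v,m)+\cR(v,m)=0$, where
\begin{gather*}
\cR:=\bigl[\Delta\widetilde W+F(\widetilde W)\bigr]+\chi_R\bigl[i\partial_tW_g-im_1\Lambda W+m_2W\bigr]+\Psi(x,g,v),\\
\Psi:=F(\widetilde W+v)-F(\widetilde W)-\chi_R\bV v.
\end{gather*}

\emph{The nonlinear terms.} We claim that on any set where $\|v\|_{\cX_1}+|m|_1\lesssim\eps^2$,
\begin{equation}\label{Rest}
\begin{gathered}
\|\cR(v,m)\|_{\cN_1}\lesssim R^{-1}\eps^2,\\
\|\cR(v,m)-\cR(\tilde v,\tilde m)\|_{\cN_0}\lesssim R^{-1}\bigl(\|v-\tilde v\|_{\cX_0}+|m-\tilde m|_0\bigr).
\end{gathered}
\end{equation}
Observe that $|g|_1\lesssim R^2|m|_0\lesssim R^{4-d}\leq R^{-1}$. In the same way, $\eps^2|g-\tilde g|_1\lesssim R^{-1}|m-\tilde m|_0$.

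The first bracket in $\cR$ is supported in $R/2\leq r\leq R$, vanishes at $g=0$, and has $g$-derivatives of size $O(R^{-d})$. Its $\cN_j$ norm is thus $O(\eps^2|g|_1)$. The second bracket is linear in $m$, with coefficients that vanish at $g=0$ and have $g$-derivatives of size $O(W)$. Since $\int rW\,dr<\infty$, its $\cN_j$ norm is $O(|g|_1|m|_j)$. The corresponding bounds for differences hold too, so both brackets satisfy \eqref{Rest}.

For the last term, we have $\Psi(x,g,0)=0$, $|\partial_g\Psi|\lesssim\eps^2V1_{r\leq R}$, and
$$
|\partial_v\Psi|\lesssim\varpi(r):=\bigl(R^{-1}V+\eps^2W^{p-2}\bigr)1_{r\leq R}+R^{-4}(r/R)^{-\frac{2(d-1)}{d-2}}1_{r>R}.
$$
Indeed, for $r\leq cR$ with $c$ small, $|v|\leq W/4$ and we may use $|F''|\lesssim W^{p-2}$. For $r\geq cR$ we use only $|F'(z)|\lesssim|z|^{p-1}$, together with $W+|v|\lesssim\eps^2\la r/R\ra^{-(d-1)/2}$ and $\eps^{2(p-1)}=R^{-4}$. As $W^{p-2}\sim\la r\ra^{d-6}$,
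$$
\int_0^\infty r\la r/R\ra^{-1}\varpi(r)\,dr\lesssim R^{-1}+\eps^2R^{d-4}+R^{-2}\lesssim R^{-1}.
$$
The chain rule and the mean value theorem now complete the proof of \eqref{Rest}.

\emph{The first approximation.} Let $\phi_R(t,x):=\eps^2\phi(t/R^2,x/R)$ and $c(t):=\phi_R(t,0)$. With $H_\pm$ and $\gamma_\pm$ from Lemma~\ref{L:H}, set
$$
h:=c_1H_++ic_2H_-,\qquad v^0:=\phi_R+\chi_Rh,\qquad m^0:=(\gamma_-c_2,-\gamma_+c_1).
$$
Then $\|v^0\|_{\cX_1}+|m^0|_1\lesssim\eps^2$. By \eqref{Heq},
$$
\cP(v^0,m^0)=\chi_R\bV(\phi_R-c)+i\chi_Rh_t+[\Delta,\chi_R]h+\chi_R(\chi_R-1)\bV h.
$$
This is supported in $r\leq R$, where its $|\cdot|_1$ norm is $O(\eps^2R^{-1}\la r\ra^{-3}+\eps^2R^{-2}\la r\ra^{-1})$. Hence $\|\cP(v^0,m^0)\|_{\cN_1}\lesssim R^{-1}\eps^2$.

\emph{The fixed point.} The ball $\{\|w\|_{\cX_1}+|m|_1\leq\eps^2\}$ is complete in the weaker norm $\|w\|_{\cX_0}+|m|_0$. Send $(w,m)$ to the image of
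$$
-\cP(v^0,m^0)-\cR(v^0+w,m^0+m)
$$
under the map of Proposition~\ref{P:linear}. By the estimates above, this is a contraction of the ball for large $R$. Its fixed point obeys
$$
\|w\|_{\cX_1}\lesssim R^{-1}\eps^2\quad\text{and}\quad\|w\|_{C(I;\dot H^1)}\lesssim R^{-1}\eps.
$$
Let $v=v^0+w$. The pointwise bound $|v|\lesssim\eps^2\la r/R\ra^{-(d-1)/2}$ gives the second part of \eqref{close}. Thus $u=\widetilde W+v$ lies in $C_t\dot H^1_x\cap L^{2p}_{t,x}$ and satisfies \eqref{nls} in the sense of distributions. It is therefore a solution.

\emph{The kinetic energy.} Write $u=W_g+\tilde v$, so that
$$
\tilde v=\phi_R+\chi_Rh+w-(1-\chi_R)(W_g-W).
$$
Each of the last three terms has $\dot H^1$ norm $O(\eps/R)$, while $\|\phi_R\|=\eps\|\phi_0\|$. This gives the first part of \eqref{close}. It also gives \eqref{ener}, by \eqref{taylor} at $t=0$, since $\int V|\phi_R|^2\,dx=o(\eps^2)$. Finally,
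$$
|\tilde v|\lesssim\eps^2,\qquad|\tilde v-c-h|\lesssim\eps^2\la r\ra/R,\qquad\|F(W_g)-W^p\|_1\lesssim1/R.
$$
By Lemma~\ref{L:H}, it follows that $\la F(W_g),\tilde v\ra=Ac_1+O(\eps^2/R)$. We insert this into the identity $\|u\|^2=\|W\|^2+2\la F(W_g),\tilde v\ra+\|\tilde v\|^2$ to obtain \eqref{kin}.
\end{proof}

\section{Global solutions}\label{S:global}

Proposition~\ref{P:local} and Lemma~\ref{L:B}(ii) already give the lower bounds on $\cS$ and $\cS_*$. To obtain global solutions, we add a tiny perturbation that makes the solution leave $W$, with decreasing kinetic energy, shortly before the ends of $I$.

Let $\cL f:=i(\Delta f+\bV f)$, acting on radial $L^2$ regarded as a real Hilbert space. By \cite[Lemma~5.1]{DM} and \cite[Lemma~2.2]{LZ}, there are $e_0>0$ and a non-zero Schwartz function $\cY$ with $\cL\cY=e_0\cY$ and $\cL\overline\cY=-e_0\overline\cY$.

\begin{lemma}[The unstable direction]\label{L:gap}
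We may normalize $\cY$ so that $\la W^p,\cY\ra=-1$. Moreover, $\R\cY$ has a closed invariant complement $\mathcal H$ containing $\overline\cY$. In a suitable equivalent norm on $\mathcal H$, the restriction of $e^{\cL}$ has norm at most $e^{e_0/2}$.
\end{lemma}

\begin{proof}
By local smoothing, the map $f\mapsto Ve^{it\Delta}f$ is compact from $L^2$ to $L^2([0,1]\times\R^d)$. Duhamel's formula then shows that $e^{\cL}-e^{i\Delta}$ is compact. Hence the spectral subspace $\mathcal U$ of $e^{\cL}$ corresponding to moduli at least $e^{e_0/3}$ is finite-dimensional. It is invariant under $e^{t\cL}$, and so it lies in $H^2$. Its elements decay as $t\to-\infty$. Since the linear flow conserves $Q$, we have $Q=0$ on $\mathcal U$.

If $f\in\mathcal U$ and $\la W^p,f\ra=0$, then Lemma~\ref{L:spec} forces $\cL f=0$, and so $f=0$. Thus $\mathcal U=\R\cY$ and $\la W^p,\cY\ra\neq0$. We take for $\mathcal H$ the complementary spectral subspace; the norm exists by the spectral radius formula.
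\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lower}]
Let $\delta:=a(2-a)\Theta\eps^2$. Apply Proposition~\ref{P:local} with $\phi_0=-aA\psi_n$, where $\psi_n$ comes from Lemma~\ref{L:B}(ii) and $n$ is large and fixed. For large $R$, the resulting solution obeys
$$
\sup_{t\in I}\|u(t)\|^2\leq\|W\|^2-(1-\tfrac\gamma2)\delta\quad\text{and}\quad E(u)\geq E(W)+(1-\tfrac\gamma2)\tfrac{a^2}2\Theta\eps^2.
$$
Let $\tilde u$ be the maximal-lifespan solution with
$$
\tilde u(0)=u(0)+\eta(\cY+\overline\cY),\qquad\eta:=e^{-(1-\gamma/2)e_0R^2}.
$$
Then $E(\tilde u)=E(u)+O(\eta)$, which gives the claimed bound on the energy. We study $y:=\tilde u-u$ for positive times; negative times follow by time reversal. As $F(u)$ and $F(\tilde u)$ lie in $L^2_{t,x}$ locally in time, $y$ belongs to the $L^2$ Strichartz spaces.

By \eqref{taylor}, we have $\|\tilde u-W\|^2\lesssim\eps^2+\int V|\tilde u-W|^2\,dx$ whenever the left-hand side is small. By \eqref{close} and continuity,
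\begin{equation}\label{H1fromL2}
\|\tilde u(t)-W\|\lesssim\|y(t)\|_2+\eps+R^{4-d}
\end{equation}
for as long as $t\in I$ and $\|y\|_2$ has remained small. At such a time, suppose that $[t,t+1]\subset I$. By Lemma~\ref{L:stab}, both $u$ and $\tilde u$ are close to $W$ in $L^{2p}_{t,x}$ on this interval. Hence $|F(\tilde u)-F(u)-\bV y|$ is bounded by $|y|$ times a function with small $L^{(d+2)/2}_{t,x}$ norm. The Strichartz inequality gives
$$
\sup_{0\leq\tau\leq1}\|y(t+\tau)-e^{\tau\cL}y(t)\|_2\leq\vartheta\|y(t)\|_2,
$$
where $\vartheta$ is as small as we wish if $R$ is large and $\|y(t)\|_2$ is small.

At integer times, write $y(j)=\xi_j\cY+y^j$ with $y^j\in\mathcal H$. Fix a small $\vartheta$, depending on $\gamma$, and then a small $\xi_*>0$, both independent of $R$. By Lemma~\ref{L:gap} and induction, for as long as $\xi_j\leq\xi_*$ and $j+1\leq R^2$,
$$
\xi_{j+1}=\bigl(e^{e_0}+O(\vartheta)\bigr)\xi_j\quad\text{and}\quad\|y^j\|_2\lesssim\bigl(e^{-je_0/3}+\vartheta\bigr)\xi_j.
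$$
As $\xi_0=\eta$, the first integer $t_1$ with $\xi_{t_1}>\xi_*$ satisfies $(1-\frac34\gamma)R^2\leq t_1\leq R^2-1$. By \eqref{H1fromL2} and Lemma~\ref{L:stab},
\begin{equation}\label{Sbig}
S_{[0,t_1]}(\tilde u)\geq(1-\gamma)R^2\|W\|_{2p}^{2p}.
\end{equation}
Moreover, $\la W^p,y\ra\leq-c\|y\|_2+O(\eta)$ on $[0,t_1]$, with $c>0$ independent of $\xi_*$. The term $O(\eta)$ accounts for a bounded initial interval of time.

By conservation of energy and the boundedness of $u$,
$$
\|\tilde u\|^2-\|u\|^2=2\la F(u),y\ra+O\bigl(\eta+\|y\|_2^2+\|y\|^{p+1}\bigr).
$$
By \eqref{close}, $F(u)\to W^p$ in $L^2$. Also, $(\eps+R^{4-d})^{p+1}=o(\eps^2)$, because $2d(d-4)>(d-2)^2$ for $d\geq5$. Using \eqref{H1fromL2}, we conclude that
$$
\|\tilde u(t)\|^2\leq\|u(t)\|^2-c\|y(t)\|_2+o(\eps^2)\quad\text{for }0\leq t\leq t_1.
$$
So $\|\tilde u\|^2<\|W\|^2-(1-\gamma)\delta$ on $[0,t_1]$. In addition, $\|W\|^2-\|\tilde u(t_1)\|^2\gtrsim\xi_*$, so $\tilde u(t_1)$ stays a fixed distance from $\cW$.

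Suppose that along a sequence $R\to\infty$ there is a first time $t_2>t_1$ with $\|\tilde u(t_2)\|^2=\|W\|^2-(1-\gamma)\delta$. Both the energy and the kinetic energy of $\tilde u(t_2)$ converge to those of $W$. By the compactness of optimizing sequences for the Sobolev inequality \cite{Lions}, $\dist(\tilde u(t_2),\cW)\to0$. Applying Lemma~\ref{L:stab} backward from $t_2$, we see that $S_{[t_1,t_2]}(\tilde u)\to\infty$. In view of \eqref{Sbig}, Proposition~\ref{P:toW} applies on $[0,t_2]$ and gives $\dist(\tilde u(t_1),\cW)\to0$. This is a contradiction.

Thus, for large $R$, the bound on the kinetic energy holds throughout the lifespan of $\tilde u$. By Theorem~\ref{T:KV}, $\tilde u$ is global. Adding \eqref{Sbig} to its counterpart for negative times completes the proof.
\end{proof}

\appendix

\section{Properties of $W$}\label{A:W}

From $\Delta W+W^p=0$ and the symmetries, one obtains
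\begin{gather*}
L_-W=L_+\Lambda W=L_+\partial_jW=0,\qquad L_+W=-(p-1)W^p,\\
L_-(x_jW)=-2\partial_jW,\qquad\la W,\Lambda W\ra=-\|W\|_2^2.
\end{gather*}
The function $\Lambda W$ is positive for $r^2<d(d-2)$ and negative for $r^2>d(d-2)$.

\begin{lemma}[Non-degeneracy, \cite{BE}]\label{L:spec}
The problem $-\Delta f=\omega Vf$ has an orthogonal basis of eigenfunctions in $\dot H^1$, with eigenvalues tending to infinity. The two lowest eigenvalues are $1$ and $p$. Their eigenspaces are spanned by $W$ and by $\Lambda W,\partial_1W,\dots,\partial_dW$, respectively.
\end{lemma}

Consequently, there is a constant $C$ such that for all real $f\in\dot H^1$,
\begin{equation}\label{nonneg}
\la L_-f,f\ra\geq0\quad\text{and}\quad\la L_+f,f\ra\geq-C\la W^p,f\ra^2.
\end{equation}
The conditions \eqref{orth} define a closed complement to the span of $iW$, $\Lambda W$, and the $\partial_jW$. Hence, for $C$ large,
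\begin{equation}\label{coercive}
\|v\|^2\lesssim Q(v)+C\la W^p,v_1\ra^2\quad\text{whenever $v$ obeys \eqref{orth}.}
\end{equation}

Let $Z_+=\Lambda W$ and $Z_-=W$. Let $\Xi_\pm$ be radial solutions of $L_\pm\Xi_\pm=0$ on $r>0$ with $r^{d-1}(Z_\pm\Xi_\pm'-Z_\pm'\Xi_\pm)=1$. Reduction of order shows that $|\Xi_\pm|+r|\Xi_\pm'|\lesssim1+r^{2-d}$. The radial distributional solutions of $L_\pm w=g$ are given by
\begin{equation}\label{voc}
w(r)=Z_\pm(r)\Bigl[c+\int_1^r\Xi_\pm g\,\rho^{d-1}d\rho\Bigr]-\Xi_\pm(r)\int_0^rZ_\pm g\,\rho^{d-1}d\rho.
\end{equation}

\begin{lemma}[Response to a constant background]\label{L:H}
There are $\gamma_\pm\in\R$ and smooth real radial functions $H_\pm$ with $|H_\pm|+\la r\ra|H_\pm'|\lesssim\la r\ra^{-1}$ such that
\begin{equation}\label{Heq}
L_+(1+H_+)=\gamma_+W\quad\text{and}\quad L_-(1+H_-)=\gamma_-\Lambda W.
\end{equation}
Moreover, $\la W^p,1+H_+\ra=A$.
\end{lemma}

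\begin{proof}
We must solve $L_+H_+=pV+\gamma_+W$ and $L_-H_-=V+\gamma_-\Lambda W$. Both right-hand sides are $O(\la r\ra^{-3})$. Choose $\gamma_\pm$ to make them orthogonal to $Z_\pm$. The last integral in \eqref{voc} is then $O(1/r)$ at infinity, and the bounds follow.

Since $pV\Lambda W=(x\cdot\nabla+\frac{d+2}2)W^p$ has integral $-\frac{d-2}2\|W\|_p^p$, our choice is $\gamma_+\|W\|_2^2=-\frac{d-2}2\|W\|_p^p$. Pairing the equation for $H_+$ with $W$ gives
$$
-(p-1)\la W^p,H_+\ra=\bigl(p-\tfrac{d-2}2\bigr)\|W\|_p^p.
$$
Thus $(p-1)\la W^p,1+H_+\ra=\frac{d-4}2\|W\|_p^p$, which is the last claim.
\end{proof}

The final lemma is a radial form of the absence of embedded eigenvalues, which Kim \cite{Kim} proved without symmetry. We include a direct proof of the statement that we use.

\begin{lemma}[A non-decaying solution]\label{L:grow}
Let $k>0$, and let $(y_1,y_2)$ be the regular radial solution of
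$$
L_+y_1=-k^2y_2,\qquad L_-y_2=-k^2y_1,\qquad y_1(0)=0,\quad y_2(0)=1.
$$
Then $y_1>0$ for $r>0$, and $\inf y_2>0$.
\end{lemma}

\begin{proof}
Near the origin, $y_1=\frac{k^2}{2d}r^2+o(r^2)$. The second equation can be written as
\begin{equation}\label{y2}
r^{d-1}W^2(y_2/W)'=k^2\int_0^rWy_1\,\rho^{d-1}d\rho.
\end{equation}
Suppose that $y_1$ has a first positive zero $r_1$. By \eqref{y2}, $y_2/W$ is positive and increasing on $[0,r_1]$. Hence so is $\varrho:=y_2/W^p$.

Let $\psi$ solve $L_+\psi=0$ on $r>0$ with $\psi(r_1)=0$ and $\psi'(r_1)=-1$. For smooth radial $f$ with $f(0)=0$, Green's identity gives
$$
-\int_0^{r_1}\psi\,L_+f\,\rho^{d-1}d\rho=r_1^{d-1}f(r_1).
$$
We apply this to $f=y_1$ and to $f=-rW'$, for which $L_+f=-2W^p$. The result is
$$
\int_0^{r_1}\psi W^p\varrho\,\rho^{d-1}d\rho=0\quad\text{and}\quad\int_0^{r_1}\psi W^p\rho^{d-1}d\rho>0.
$$
As $\Lambda W$ has only one zero, Sturm's separation theorem shows that $\psi$ has at most one zero $r_0$ in $(0,r_1)$. Put $r_0=0$ if there is none. Then $\psi\cdot(\varrho-\varrho(r_0))\geq0$ on $(0,r_1)$, which contradicts the last display.

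Thus $y_1>0$ for all $r>0$. Now \eqref{y2} gives $(y_2/W)'\gtrsim_kr^{d-3}$ for $r\geq1$, and so $\inf y_2>0$.
\end{proof}

\end{document}
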